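\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem*{MainEstimates}{Main Energy Estimates}
\newtheorem*{Scattering}{The Scattering Theorem}
\newtheorem*{Stability}{The Stability Theorem}
\newtheorem*{Genericity}{The Genericity Theorem}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\D}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}

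\title[Stability of large Alfv\'en waves]{On the stability of nonlinear Alfv\'en waves of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The ideal incompressible MHD system carries Alfv\'en waves of any shape and any amplitude along a constant magnetic field. Chandrasekhar showed in 1956 that such solutions have no exponentially growing modes, but their nonlinear stability has been known only at small amplitude. In this paper, we characterize the localized Alfv\'en waves in $\R^3$ whose small perturbations are global and stay comparable to their initial size in weighted Sobolev norms. This happens if and only if no magnetic field line is trapped and an explicit skew-adjoint operator has no eigenvalue. A trapped line causes norm inflation. Among the waves without trapped lines, the spectral condition holds on an open dense set, but not everywhere. The proof combines a limiting absorption principle with weighted energy estimates that are uniform in the positions of the waves.
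\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A conducting fluid drags its magnetic field lines along with it, and the lines resist bending like strings under tension. The resulting oscillations are the Alfv\'en waves \cite{Alfven}. Soon after their discovery, Wal\'en \cite{Walen} noticed that in an incompressible fluid they need not be small: a disturbance of any size can run along the field without distortion. Large Alfv\'en waves are common in the solar wind, where they can fold the field lines back on themselves \cite{Kasper}. We ask which of these waves are stable.

The velocity $v$, the magnetic field $b$ and the total pressure $p$ of an ideal incompressible plasma in $\R^3$ satisfy
\[
\D_tv+v\cdot\nabla v+\nabla p=b\cdot\nabla b,\qquad \D_tb+v\cdot\nabla b=b\cdot\nabla v,\qquad \dv v=\dv b=0.
\]
We take the background field to be $e_3=(0,0,1)$ and use the Els\"asser variables $z_\pm=v\pm(b-e_3)$. Let $\PP$ be the orthogonal projection onto the space $L^2_\sigma$ of square integrable divergence free fields. The system becomes
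\begin{equation}\label{MHD}
(\D_t\mp\D_3)z_\pm+\PP(z_\mp\cdot\nabla z_\pm)=0,\qquad \dv z_\pm=0.
\end{equation}
By a \emph{profile} we mean a real divergence free Schwartz vector field. Every profile $U$ gives an exact solution
\begin{equation}\label{wave}
z_+=U(x+te_3),\qquad z_-=0.
\end{equation}
We call the coordinates $(t,x+te_3)$ the \emph{frame of the wave}. An observer in this frame sees the steady state
\[
v=b=\tfrac12B,\qquad B=2e_3+U.
\]
This is the equipartition solution whose stability was studied by Chandrasekhar \cite{Chandra}. He proved that it has no exponentially growing normal modes, whatever its size. This does not decide whether nearby solutions stay close to it, or even whether they stay smooth.

\medskip

Let us recall what is known about the nonlinear problem. Bardos, Sulem and Sulem \cite{BSS} proved global existence and scattering for \eqref{MHD} when both $z_+$ and $z_-$ are small and localized. He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CaiLei}, and Wei and Zhang \cite{WZ} gave proofs that also allow a small dissipation. Li and Yu \cite{LiYu} put a position parameter into the weights and obtained energy estimates that are independent of it. This allowed them to solve backwards from an arbitrarily late time, and so to prove that a small solution with vanishing scattering fields is zero. Later works treat inverse scattering \cite{Li}, rates of convergence \cite{DuanLi} and free boundaries in two dimensions \cite{CaiLei2,Cai}. In all of these results both Els\"asser variables are small.

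The large data results that we know concern other situations. With viscosity and resistivity, one Els\"asser variable may be large if the other is small relative to the dissipation \cite{HHW}. Abe \cite{Abe} proved orbital stability of a large force-free field in the energy norm, for axisymmetric weak ideal limits; that solution is not of the form \eqref{wave}. Large traveling waves of wave equations with null structure were studied by Cha and Shao \cite{ChaShao} and by Anderson and Zbarsky \cite{AZ}; those equations have no pressure. To our knowledge, the nonlinear stability of the waves \eqref{wave} beyond the small data regime has been open.

\medskip

The linearized problem indicates what to expect. In the frame of the wave, it reads
\[
\D_tw_-+L_Uw_-=0,\qquad \D_tw_+=-\PP(w_-\cdot\nabla U),\qquad\text{where}\quad L_Uw=\PP(B\cdot\nabla w).
\]
The operator $L_U$ is skew-adjoint on the complex space $L^2_\sigma$, with domain $\{w\in L^2_\sigma: B\cdot\nabla w\in L^2\}$. This explains Chandrasekhar's result. However, $w_-$ keeps deforming the wave for as long as the two overlap, so stability should require that $w_-$ gets through the wave. Without the projection $\PP$, the field $w_-$ would be carried along the lines of $B$, and it would get through exactly when all these lines escape to infinity. The projection couples different lines, and for large $U$ it can create bound states. We are led to two conditions.

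\begin{Definition}
A profile $U$ is {\bf non-trapping} if no complete integral curve of $B=2e_3+U$ is bounded. It is {\bf transparent} if, in addition, $L_U$ has no eigenvalue.
\end{Definition}

We now set up the notation for our results. We fix $\omega\in(1,\frac43)$ and an integer $N\geqslant4$. We write $x=(x_h,x_3)$ and $\jb{x}=(1+|x|^2)^{1/2}$, and $\|\cdot\|$ is the norm of $L^2(\R^3)$. For a weight $M$, let
\[
\|f\|_{k,M}^2=\sum_{|\alpha|\leqslant k}\|M\D^\alpha f\|^2.
\]
Let $\cX$ be the space of divergence free fields with $\|f\|_\cX=\|f\|_{N,\jb{x_3}^\omega}<\infty$. We allow one large wave in each family. Given two profiles $U_\pm$, we define the waves, the perturbations and the weights by
\[
V_\pm(t,x)=\pm U_\pm(te_3\pm x),\qquad w_\pm=z_\pm-V_\pm,\qquad m_\pm=\jb{t\pm x_3}^\omega,
\]
and we measure the perturbation by
\[
\cE(t)=\|w_+(t)\|_{N,m_+}+\|w_-(t)\|_{N,m_-}.
\]
Data will be posed at a time $t=a$, when the waves are centered at $\mp ae_3$. Up to a translation in time, $m_\pm$ are the weights of \cite{LiYu} and $a$ is their position parameter.

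\begin{MainEstimates}
Let $U_\pm$ be transparent profiles. Put $\sigma=0$ if $U_-=0$ or if both profiles have compact support, and $\sigma=1$ otherwise. There are constants $a_0,\varepsilon_0,C>0$, depending only on $U_\pm$, $N$ and $\omega$, with the following property. If $|a|\geqslant a_0$ and $\cE(a)\leqslant\varepsilon_0$, then the solution of \eqref{MHD} exists on the whole component of $\{|t|\geqslant a_0\}$ that contains $a$, and there
\begin{equation}\label{main}
\cE(t)\leqslant C\big(\cE(a)+\sigma|t^{-1}-a^{-1}|\big).
\end{equation}
\end{MainEstimates}

The term with $\sigma$ accounts for the overlap of the tails of the two waves. Since \eqref{main} is uniform in $a$ and holds on both sides of $t=a$, it gives a scattering theory with two large components.

\begin{Scattering}
For each solution above with $a\geqslant a_0$, there are $W_\pm\in\cX$ such that
\begin{equation}\label{scat}
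\|w_\pm(t,\cdot\mp te_3)-W_\pm\|_{H^{N-1}}\leqslant Ct^{1-\omega},\qquad t\geqslant a_0.
\end{equation}
Conversely, if $\|W_+\|_\cX+\|W_-\|_\cX\leqslant\varepsilon_0$, then \eqref{scat} holds for some solution of \eqref{MHD} on $[a_0,\infty)$.
\end{Scattering}

We return to the single wave \eqref{wave}, so that $U_+=U$ and $U_-=0$. We call it {\bf stable} if there are $\varepsilon_0,C>0$ such that every solution with $\cE(0)\leqslant\varepsilon_0$ is global and satisfies
\begin{equation}\label{stable}
\sup_{t\in\R}\cE(t)\leqslant C\cE(0).
\end{equation}
For $U=0$ this is the form of the energy estimate in \cite{LiYu}. Our main results are the following two theorems.

\begin{Stability}
The Alfv\'en wave \eqref{wave} is stable if and only if its profile is transparent.

If $B$ has a bounded complete integral curve, then more is true. For every $\varepsilon>0$ there are data with $w_+(0)=0$, $w_-(0)\in C_c^\infty$ and $\cE(0)\leqslant\varepsilon$, whose solution satisfies $\|z_-(T)\|_{H^N}\geqslant\varepsilon^{-1}$ at some time $T$ of its lifespan.
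\end{Stability}

\begin{Genericity}
\leavevmode
\begin{enumerate}[(i)]
\item The transparent profiles form an open set for the $L^\infty$ norm. It contains all profiles with $\|U\|_{L^\infty}<\frac23$.
\item The transparent profiles are dense among the non-trapping ones, in the Schwartz topology. In fact, if $\mathcal K$ is a compact set of non-trapping profiles, then the identity map of $\mathcal K$ is a uniform limit of continuous maps whose values are all transparent.
\item There are compactly supported profiles with $U^3\equiv0$, hence non-trapping, that are not transparent.
\end{enumerate}
\end{Genericity}

\begin{Remark}
Non-trapping is not a smallness condition. It holds if $B^3>0$. It also holds if $B$ is the image of $2e_3$ under any compactly supported volume preserving diffeomorphism. Hence there are stable waves with arbitrarily large amplitude, and stable waves with folded field lines. By (i), every wave with $|b-e_3|<\frac13$ is stable, whatever its energy and current. The second assertion in (ii) says that the exceptional profiles have infinite codimension, in the sense that a compact family of any dimension can be moved off them.
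\end{Remark}

\begin{Remark}
For a non-trapping profile with an eigenvalue we prove that \eqref{stable} fails. We do not decide whether these exceptional waves are stable in some weaker sense.
\end{Remark}

The scheme of the proof comes from \cite{LiYu}: we use the separation of the two families through weighted estimates that are uniform in the position parameter and can be run in either direction of time. Here the parameter has a further role. The errors caused by commuting the weights with $L_U$, and the linear coupling between the two waves, are not small in amplitude, but they gain a negative power of $a_0$. This reduces the problem to an unweighted decay estimate for $e^{-tL_U}$.

Several other tools are borrowed. We express fluxes through Alinhac's ghost weight \cite{Alinhac}, as Cai and Lei \cite{CaiLei} did, but we adapt it to the field lines of the wave. The decay estimate follows the methods of Kato \cite{Kato} and Mourre \cite{Mourre}; for wave equations, a characterization of local energy decay by geometric and spectral conditions is due to Metcalfe, Sterbenz and Tataru \cite{MST}. Removing embedded eigenvalues by a perturbation is in the spirit of \cite{AHS}. The instability proof uses short waves \cite{FV,LH} and Koch's idea \cite{Koch} that a flow map with unbounded gradient is incompatible with stability in strong norms.

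Section \ref{energy} proves the Main Energy Estimates. Section \ref{proofs} contains the proofs of the three theorems.

\section{The energy estimates near large Alfv\'en waves}\label{energy}

The system \eqref{MHD} has the two symmetries
\[
z_\pm(t,x)\mapsto-z_\mp(t,-x),\qquad z_\pm(t,x)\mapsto z_\pm(-t,-x).
\]
The first exchanges $U_+$ with $U_-$ and $m_+$ with $m_-$. The second reverses time, preserves the weights, and replaces $U_\pm$ by the profiles $U_\pm(-\,\cdot)$, which are again transparent. It is therefore enough to work forwards in time and to estimate $w_-$.

Let $a_0\geqslant1$. If both profiles have compact support, we take $a_0$ so large that $V_+$ and $V_-$ have disjoint supports for $|t|\geqslant a_0$. Consider a solution on an interval $I=[a,t_*]\subset\{|t|\geqslant a_0\}$, and put
\begin{gather*}
\cA=\sup_I\cE+\sum_{+,-}\Big(\int_I\|w_\pm\|^2_{N,m_\pm m_\mp^{-1/2}}\,dt\Big)^{\frac12},\\
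\delta=\cE(a)+\sigma|t_*^{-1}-a^{-1}|,\qquad \cB=\delta+a_0^{-\frac13}\cA+\cA^2.
\end{gather*}
The Main Energy Estimates will follow by a continuity argument from the inequality
\begin{equation}\label{goal}
\cA\leqslant C_0\cB.
\end{equation}
The constant $C_0$ and the constants implicit in $\lesssim$ may depend on the profiles, $N$ and $\omega$. They do not depend on $a_0$, $a$ or $t_*$.

\subsection{Preliminary bounds on the pressure}

For divergence free fields $f$ and $h$, we put
\[
\Pi(f,h)=(-\Delta)^{-1}\D_i\D_j(f^ih^j),\qquad\text{so that}\qquad \PP(f\cdot\nabla h)=f\cdot\nabla h+\nabla\Pi(f,h).
\]
The form $\Pi$ is symmetric, and Plancherel's theorem gives
\begin{equation}\label{Pi L2}
\|\Pi(f,h)\|\leqslant\|f\|_{L^\infty}\|h\|.
\end{equation}
We recall that the Riesz transforms are bounded for the norm $\|\jb{x}^\gamma\cdot\|$ when $|\gamma|<\frac32$, since $\jb{x}^{2\gamma}$ is then an $A_2$ weight on $\R^3$ \cite[Chapter V]{Stein}.

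\begin{Lemma}[Linear pressure]\label{linear pressure}
Let $U$ be a profile and $k\geqslant0$. For divergence free $w$,
\[
\|\Pi(U,w)\|_{k+1,\jb{x}^\omega}+\|\PP(w\cdot\nabla U)\|_{k,\jb{x}^\omega}\lesssim\|w\|_{k,\jb{x}^{-4}}.
\]
If $w_n$ are divergence free and $\jb{x}^{-4}w_n\rightharpoonup\jb{x}^{-4}w$ weakly in $L^2$, then $\Pi(U,w_n)\to\Pi(U,w)$ strongly in $L^2$.
\end{Lemma}
\begin{proof}
The function $\Pi(U,w)$ is a sum of double Riesz transforms of $U^iw^j$, and by symmetry $\nabla\Pi(U,w)=(\PP-1)(w\cdot\nabla U)$. The estimate follows since $\omega<\frac32$ and $U$ is a Schwartz field. The last assertion follows from the case $k=0$ and Rellich's theorem.
\end{proof}

We call a positive weight $M=M(x_3)$ \emph{admissible} if $M(r)\lesssim\jb{r-r'}^{3\omega/2}M(r')$ for all $r,r'$. The next lemma uses the same splitting of the Newtonian potential as \cite{HXY,LiYu}.

\begin{Lemma}[Quadratic terms]\label{quadratic}
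Let $M_1,M_2$ be admissible, $M=M_1M_2$ and $k\geqslant3$. For divergence free $f$ and $h$,
\[
\|f\cdot\nabla h\|_{k-1,M}+\sum_{|\alpha|\leqslant k}\|M[\D^\alpha,f\cdot\nabla]h\|\lesssim\|f\|_{k,M_1}\|h\|_{k,M_2},\qquad \|M_1f\|_{L^\infty}\lesssim\|f\|_{k,M_1}.
\]
If $M$ is also admissible, then $\|\nabla\Pi(f,h)\|_{k,M}\lesssim\|f\|_{k,M_1}\|h\|_{k,M_2}$.
\end{Lemma}
\begin{proof}
On each slab $\{|x_3-j|<1\}$, $j\in\mathbb Z$, the weights are comparable to constants, and $H^{k-1}$ is an algebra contained in $L^\infty$. Summing over the slabs gives the first two estimates. It also gives $\|\D_if^j\D_jh^i\|_{k-1,M}\lesssim\|f\|_{k,M_1}\|h\|_{k,M_2}$.

Let $E=(4\pi|x|)^{-1}$, and let $\theta\in C_c^\infty$ equal $1$ near the origin. Then
\[
\nabla\Pi(f,h)=\nabla(\theta E)*(\D_if^j\D_jh^i)+K_{ij}*(f^ih^j),\qquad K_{ij}=\nabla\D_i\D_j\big((1-\theta)E\big).
\]
The Fourier transform of $\theta E$ is $O(\jb{\xi}^{-2})$, so the first convolution maps $H^{k-1}$ to $H^k$. Its kernel has compact support, so it does the same with the weight $M$.

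All derivatives of $K_{ij}$ are $O(\jb{x}^{-4})$, and hence $\|\D^\alpha K_{ij}(\cdot,r)\|_{L^2(\R^2)}\lesssim\jb{r}^{-3}$. Since $\omega<\frac43$, the function $\jb{r}^{3\omega/2-3}$ is integrable. Young's inequality, first in $x_h$ and then in $x_3$, gives
\[
\|K_{ij}*(f^ih^j)\|_{k,M}\lesssim\big\|M|f||h|\big\|_{L^2_{x_3}L^1_{x_h}}\leqslant\|M_1f\|_{L^\infty_{x_3}L^2_{x_h}}\|M_2h\|\lesssim\|f\|_{1,M_1}\|M_2h\|.\qedhere
\]
\end{proof}

We use the classical local theory \cite{Schmidt,CKS}, which is not affected by the constant drifts $\mp\D_3$: divergence free data in $H^N$ generate a unique solution of \eqref{MHD}, continuous in $H^N$, which extends as long as its $H^3$ norm is bounded. At top order, the energy identities below are those of transport equations with Lipschitz velocity and $L^2$ source, and are justified by Friedrichs' lemma. The perturbations satisfy
\begin{equation}\label{perturbation}
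(\D_t\mp\D_3)w_\pm+\PP(z_\mp\cdot\nabla w_\pm)=-\PP(z_\mp\cdot\nabla V_\pm).
\end{equation}

\begin{Lemma}[Bounded time intervals]\label{finite time}
A solution with data in $\cX$ is continuous with values in $\cX$. Moreover, let $U_-=0$, let $U_+=U$ be any profile, and write $\mathbf w=(w_+,w_-)$. For each $T>0$ there are $\varepsilon_T,C_T>0$ such that:
\begin{enumerate}[(i)]
\item If $\cE(0)\leqslant\varepsilon_T$, then the solution exists on $[-T,T]$, and $\cE(t)\leqslant C_T\cE(0)$ there.
\item If $\mathbf w(0)\in H^N$ and $\|\mathbf w(0)\|_{H^3}\leqslant\varepsilon_T$, then the solution exists on $[0,T]$, and in the frame of the wave
\[
\|w_-(T)-e^{-TL_U}w_-(0)\|\leqslant C_T\|\mathbf w(0)\|\,\|\mathbf w(0)\|_{H^3}.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $M$ be admissible with $|M'|\lesssim M$, and let $3\leqslant k\leqslant N$. If $f$ is divergence free and $(\D_t\mp\D_3)f+\PP(z_\mp\cdot\nabla f)=F$, then Lemma \ref{quadratic} with $M_1=1$ gives
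\begin{equation}\label{rough}
\Big|\frac d{dt}\|f\|_{k,M}\Big|\lesssim(1+\|z_\mp\|_{H^k})\|f\|_{k,M}+\|F\|_{k,M}.
\end{equation}
Apply this to $f=z_\pm$ with the bounded weights $\jb{x_3}^\omega\jb{\epsilon x_3}^{-\omega}$, which are admissible uniformly in $\epsilon\in(0,1)$. Letting $\epsilon\to0$, we see that $\|z_\pm(t)\|_\cX$ is finite and continuous. Together with weak continuity, this proves the first assertion.

When $U_-=0$, the right side of \eqref{perturbation} is either $0$ or $-\PP(w_-\cdot\nabla V_+)$. For $|t|\leqslant T$ and $M\in\{1,\jb{x_3}^\omega\}$, Lemma \ref{linear pressure} and \eqref{rough} then give
\[
\Big|\frac d{dt}\|\mathbf w\|_{k,M}\Big|\leqslant C_T(1+\|\mathbf w\|_{H^k})\|\mathbf w\|_{k,M}.
\]
This proves (i). In (ii) it proves existence and the bound $\|\mathbf w(t)\|_{H^3}\leqslant C_T\|\mathbf w(0)\|_{H^3}$. Also, $\|w_-\|$ is conserved and $\frac d{dt}\|w_+\|\lesssim\|w_-\|$. In the frame of the wave, $(\D_t+L_U)w_-=-\PP(w_+\cdot\nabla w_-)$, and the right side has norm at most $\|w_+\|\|\nabla w_-\|_{L^\infty}$. Duhamel's formula finishes the proof.
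\end{proof}

\subsection{The local energy decay for transparent profiles}

We fix a profile $U$ and write
\[
L=L_U,\qquad \rho=\jb{x_3}^{-\frac\omega2}.
\]
Let $X_t$ be the flow of $B$. We first check that $L$ is skew-adjoint. On its domain,
\[
Lw=(B\cdot\nabla w-w\cdot\nabla B)+\PP(w\cdot\nabla U).
\]
The first term generates the group of pull-backs by $X_t$ on $L^2_\sigma$, and the second is bounded. So $L$ generates a group. This group is unitary because $\re\int(B\cdot\nabla w)\cdot\bar w=0$.

\begin{Lemma}[Escape function]\label{escape}
If $U$ is non-trapping, there is a smooth function $s$ such that $B\cdot\nabla s\geqslant\frac12$ and $|s-x_3|+|\nabla s|$ is bounded. The non-trapping profiles form an open set for the $L^\infty$ norm.
\end{Lemma}
\begin{proof}
Choose $R$ such that $|U|\leqslant1$ for $|x|\geqslant R$. There $B^3\geqslant1$ and $|B|\leqslant3$. An integral curve that leaves the ball $\{|x|\leqslant R\}$ and returns to it must therefore return within time $2R$. Hence the curve stays in $\{|x|\leqslant7R\}$ between any two visits to the ball. If such arcs could last arbitrarily long, a limit point of their midpoints would lie on a bounded complete curve. So there is $T_0$ such that all the visits of any one curve occur in a time interval of length $T_0$.

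For large $T$ and all $x$, it follows that $X_T^3(x)-x_3\geqslant T-T_0(1+\|B\|_{L^\infty})\geqslant T/2$. We put
\[
s(x)=\frac1T\int_0^TX_t^3(x)\,dt,\qquad\text{so that}\qquad B\cdot\nabla s=\frac{X^3_T(x)-x_3}{T}\geqslant\frac12.
\]
The bounds on $s$ hold because $B$ and $\nabla B$ are bounded. Finally, any field $\widetilde B$ uniformly close to $B$ satisfies $\widetilde B\cdot\nabla s\geqslant\frac14$, which excludes bounded complete curves.
\end{proof}

\begin{Lemma}[Virial inequality]\label{virial}
Let $s$ be smooth, with $\nabla s$ bounded and $B\cdot\nabla s\geqslant c>0$. Let $w$ belong to the domain of $L$, and suppose that
\[
(\zeta+B\cdot\nabla)w+\nabla q=G\in L^2,\qquad \re\zeta\geqslant0.
\]
If $\varphi:\R\to[0,1]$ is continuous and integrable and $\sqrt{\varphi(s)}\,q\in L^2$, then
\begin{equation}\label{vir}
c\,\|\sqrt{\varphi(s)}\,w\|^2\leqslant2\|\nabla s\|_{L^\infty}\|\sqrt{\varphi(s)}\,q\|\,\|\sqrt{\varphi(s)}\,w\|+2\|\varphi\|_{L^1}\int|G||w|.
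\end{equation}
In particular, every eigenfunction $w$ of $L$ satisfies
\begin{equation}\label{vir eigen}
c\,\|w\|\leqslant2\|\nabla s\|_{L^\infty}\|\Pi(U,w)\|.
\end{equation}
\end{Lemma}
\begin{proof}
Multiply the equation by $g\bar w$, where $g=\int_{s(x)}^\infty\varphi$. The gradient $\nabla(gq)$ lies in $L^2$, so it is orthogonal to $w$. We obtain
\[
\re\zeta\int g|w|^2+\frac12\int\varphi(s)(B\cdot\nabla s)|w|^2+\re\int\varphi(s)\,q\,\nabla s\cdot\bar w=\re\int g\,G\cdot\bar w.
\]
This gives \eqref{vir}. For an eigenfunction we have $G=0$ and $q=\Pi(U,w)\in L^2$, and we let $\varphi$ increase to $1$.
\end{proof}

\begin{Proposition}[Limiting absorption]\label{LAP}
If $U$ is transparent, then $\|\rho(\zeta+L)^{-1}\PP G\|\lesssim\|\rho^{-1}G\|$ uniformly for $\re\zeta>0$.
\end{Proposition}
\begin{proof}
We first note that $\PP G=G-\nabla r$, where the Fourier transform of $r$ in $x_h$ is
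\[
\hat r(\xi_h,x_3)=\frac12\int_\R e^{-|\xi_h||x_3-y|}\Big(\operatorname{sgn}(x_3-y)\,\hat G^3-\frac{i\xi_h}{|\xi_h|}\cdot\hat G^h\Big)(\xi_h,y)\,dy.
\]
Since $\rho\in L^2(dx_3)$, this gives
\begin{equation}\label{r}
\|\rho r\|\lesssim\|r\|_{L^\infty_{x_3}L^2_{x_h}}\leqslant\|G\|_{L^1_{x_3}L^2_{x_h}}\lesssim\|\rho^{-1}G\|.
\end{equation}

Suppose that the proposition fails. Then there are solutions of $(\zeta_n+L)w_n=\PP G_n$ with $\re\zeta_n>0$, $\|\rho w_n\|=1$ and $\|\rho^{-1}G_n\|\to0$. By \eqref{r},
\begin{equation}\label{seq}
(\zeta_n+B\cdot\nabla)w_n+\nabla q_n=G_n,\qquad q_n=\Pi(U,w_n)+r_n,\qquad\|\rho r_n\|\to0.
\end{equation}
Along a subsequence, $\rho w_n\rightharpoonup\rho w$ in $L^2$. By Lemma \ref{linear pressure}, $\|\rho(q_n-q)\|\to0$, where $q=\Pi(U,w)\in H^1$. Moreover $\int|G_n||w_n|\to0$.

We apply \eqref{vir} twice, with $s$ from Lemma \ref{escape}. First take $\varphi(s)=\jb{s}^{-\omega}$, which is comparable to $\rho^2$. In the limit we get $\|\rho q\|\gtrsim1$, so $w\neq0$. Next take $\varphi$ with compact support. In the limit we get $\|\sqrt{\varphi(s)}\,w\|\leqslant4\|\nabla s\|_{L^\infty}\|q\|$. The right side does not depend on $\varphi$, so $w\in L^2_\sigma$.

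Testing \eqref{seq} against a $C_c^\infty$ field that is not orthogonal to $w$, we see that $\zeta_n$ has a finite limit $\zeta$. Hence $(\zeta+B\cdot\nabla)w+\nabla q=0$, and $w$ is an eigenfunction of $L$. This is a contradiction.
\end{proof}

\begin{Corollary}\label{LED}
Let $U$ be transparent. If $(\D_t+L)f=\PP(F+G)$ on $I=[a,t_*]$ and $f(a)\in L^2_\sigma$, then
\[
\|\rho f\|_{L^2_IL^2}\lesssim\|f(a)\|+\|F\|_{L^1_IL^2}+\|\rho^{-1}G\|_{L^2_IL^2}.
\]
\end{Corollary}
\begin{proof}
This is Kato's argument \cite{Kato}. Assume first that $f(a)=0$ and $F=0$, and extend $G$ by zero outside $I$. We take the Fourier transform in time of $e^{-\epsilon t}f$, apply Proposition \ref{LAP} and Plancherel's theorem, and let $\epsilon\to0$. This gives the estimate in this case. The energy identity then gives
\[
\|f(t_*)\|^2=2\re\int_I\int G\cdot\bar f\lesssim\|\rho^{-1}G\|_{L^2_IL^2}^2.
\]
By duality, $\|\rho\,e^{-tL}f_0\|_{L^2_IL^2}\lesssim\|f_0\|$ for all $f_0\in L^2_\sigma$. This handles $f(a)$ and, by Minkowski's inequality, $F$.
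\end{proof}

\subsection{The lowest order estimate with moving weights}

In this subsection and the next we work in the frame of the wave $V_+$, and we still call the space variable $x$. We abbreviate
\[
U=U_+,\qquad w=w_-,\qquad u=w_+,\qquad m=m_-=\jb{x_3-2t}^\omega,\qquad m'=\D_3m.
\]
In this frame $m_+=\rho^{-2}$ and $(\D_t+2\D_3)m=0$. Equation \eqref{perturbation} becomes
\begin{equation}\label{eq w}
(\D_t+B\cdot\nabla)w+\nabla q=F+G,
\end{equation}
where
\[
q=\Pi(U,w),\qquad F=-\PP(z_+\cdot\nabla V_-),\qquad G=-u\cdot\nabla w-\nabla\Pi(u,w).
\]

For $|t|\geqslant1$ we have $|t|\lesssim\jb{x_3}\jb{x_3-2t}$ and $\jb{x_3-2t}\lesssim|t|\jb{x_3}$. Also $|m'|\lesssim m\jb{x_3-2t}^{-1}$. Since $1<\omega<\frac43$, these inequalities imply
\begin{gather}
|t|^\omega\jb{x}^{-4}\lesssim\jb{x}^{-2}m\leqslant\rho m,\label{w1}\\
\jb{x}^{-1}|m'|\lesssim|t|^{-\frac13}\rho m,\label{w2}\\
m\lesssim|t|^\omega\jb{x}^\omega,\qquad\rho^{-1}|m'|\lesssim|t|^{\omega-1}\jb{x}^\omega.\label{w3}
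\end{gather}
Lemma \ref{linear pressure} and \eqref{w1} give
\begin{equation}\label{q}
|t|^\omega\|q\|_{k+1,\jb{x}^\omega}\lesssim\|w\|_{k,\jb{x}^{-2}m}\leqslant\|w\|_{k,\rho m},\qquad0\leqslant k\leqslant N.
\end{equation}

\begin{Lemma}[Separation estimates]\label{sources}
We have $\int_I\|F\|_{N,m}\,dt+\|\rho^{-1}mG\|_{L^2_IL^2}\lesssim\cB$.
\end{Lemma}
\begin{proof}
In this frame $V_-$ is a fixed profile centered at $2te_3$, and $m\leqslant\jb{x-2te_3}^\omega$. We apply Lemma \ref{linear pressure} at this center to each term of $z_+=w_+ +V_+$. The term with $V_+$ vanishes if $\sigma=0$. Using \eqref{w1} with the two waves exchanged, we get
\[
\|F\|_{N,m}\lesssim\|w_+\|_{N,\jb{x-2te_3}^{-4}}+\sigma\|U\|_{N,\jb{x-2te_3}^{-4}}\lesssim|t|^{-\omega}\|w_+\|_{N,m_+m_-^{-1/2}}+\sigma t^{-2}.
\]
By the Cauchy--Schwarz inequality, the integral over $I$ is $\lesssim a_0^{1/2-\omega}\cA+\delta\leqslant\cB$.

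The weights $\rho^{-2}$ and $\rho m$ and their product $\rho^{-1}m$ are admissible, uniformly in $t$. So Lemma \ref{quadratic} gives $\|\rho^{-1}mG\|\lesssim\|u\|_{N,\rho^{-2}}\|w\|_{N,\rho m}$, whose norm in $L^2(I)$ is at most $\cA^2$.
\end{proof}

The next proposition is the only place in the nonlinear argument where the spectral condition is used. Its error terms are linear in $w$, and they are small because the position parameter is large.

\begin{Proposition}\label{lowest}
We have $\|\jb{x}^{-2}mw\|_{L^2_IL^2}\lesssim\cB$.
\end{Proposition}
\begin{proof}
Write $mw=f+\nabla h$ with $f=\PP(mw)$. Then $\Delta h=m'w^3$.

\medskip
\noindent{\bf Step 1:} We show that
\begin{equation}\label{h}
\|\jb{x}^{-1}\nabla^2h\|+\|\jb{x}^{-2}\nabla h\|\lesssim|t|^{-\frac13}\|\rho mw\|.
\end{equation}
The bound on $\nabla^2h$ follows from \eqref{w2} and the weighted bound for the Riesz transforms. Next, $\nabla h=-\nabla E*(m'w^3)$, because both sides belong to $L^6$ and have the same divergence and curl. Thus
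\[
|\nabla h(x)|\lesssim\underbrace{\int_{|x-y|\leqslant1}\frac{|m'w|(y)}{|x-y|^2}\,dy}_{\mathbf{H_1}}+\underbrace{\int_{\R^3}\frac{|m'w|(y)}{\jb{x-y}^2}\,dy}_{\mathbf{H_2}}.
\]
Young's inequality gives $\|\jb{x}^{-2}\mathbf{H_1}\|\lesssim\|\jb{x}^{-2}m'w\|$, and \eqref{w2} applies again. For $\mathbf{H_2}$ we use the Cauchy--Schwarz inequality and $\int_{\R^2}\jb{x}^{-4}dx_h=\pi\jb{x_3}^{-2}$ to get
\[
\|\jb{x}^{-2}\mathbf{H_2}\|^2\lesssim\|\rho mw\|^2\iint_{\R^2}\frac{\jb{y_3}^\omega\,dx_3\,dy_3}{\jb{x_3}^2\jb{x_3-y_3}^2\jb{y_3-2t}^2}\lesssim\|\rho mw\|^2\int_\R\frac{\jb{y_3}^{\omega-2}}{\jb{y_3-2t}^2}\,dy_3.
\]
The last integrand is $\lesssim|t|^{\omega-2}\jb{y_3-2t}^{-\omega}$. Since $\omega>1$ and $\omega-2<-\frac23$, this proves \eqref{h}.

\medskip
\noindent{\bf Step 2:} We multiply \eqref{eq w} by $m$ and apply $\PP$. Both operations commute with $\D_t+2\D_3$. Since $mq\in H^1$, we have $\PP(m\nabla q)=-\PP(m'qe_3)$. Hence
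\[
(\D_t+L)f=\PP(mF+mG+\mathcal R),\qquad\mathcal R=U^3m'w-(U\cdot\nabla)\nabla h+m'qe_3.
\]
We bound the first term of $\mathcal R$ by \eqref{w2}, the second by \eqref{h}, and the third by \eqref{w3} and \eqref{q}. The result is
\[
\|\rho^{-1}\mathcal R\|\lesssim|t|^{-\frac13}\|\rho mw\|,\qquad\text{so that}\qquad\|\rho^{-1}\mathcal R\|_{L^2_IL^2}\lesssim a_0^{-\frac13}\cA.
\]
Corollary \ref{LED} and Lemma \ref{sources} now give $\|\rho f\|_{L^2_IL^2}\lesssim\cB$. Combined with \eqref{h}, this proves the proposition.
\end{proof}

\subsection{The energy and flux bounds of all orders}

Let $s$ be the escape function of $U$, so that $\jb{s}^{-\omega}$ is comparable to $\rho^2$. For a constant $K$ to be chosen, define the ghost weight
\[
g=\exp\Big(K\int_{s(x)}^\infty\jb{r}^{-\omega}dr\Big),\qquad\text{so that}\qquad B\cdot\nabla g\leqslant-\frac K2\jb{s}^{-\omega}g.
\]
For $0\leqslant k\leqslant N$, write $|\nabla^kw|^2=\sum_{|\alpha|=k}|\D^\alpha w|^2$, and define the energy and the flux of order $k$ by
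\[
E_k=\sup_I\|m\nabla^kw\|^2,\qquad D_k=\int_I\|\rho m\nabla^kw\|^2dt.
\]
We apply $\D^\alpha$ to \eqref{eq w}, multiply by $gm^2\D^\alpha w$, integrate, and sum over $|\alpha|=k$. This gives
\begin{equation}\label{identity}
\frac12\frac d{dt}\int gm^2|\nabla^kw|^2+\frac K4\int\jb{s}^{-\omega}gm^2|\nabla^kw|^2\leqslant\mathbf{I_1}+\mathbf{I_2}+\mathbf{I_3}+\mathbf{I_4},
\end{equation}
where, with summation over $|\alpha|=k$,
\begin{align*}
\mathbf{I_1}&=\frac12\int g\,(U\cdot\nabla m^2)|\D^\alpha w|^2-\int gm^2\,\D^\alpha w\cdot[\D^\alpha,U\cdot\nabla]w,\\
\mathbf{I_2}&=\int\D^\alpha q\;\D^\alpha w\cdot\nabla(gm^2),\qquad\qquad\mathbf{I_3}=\int gm^2\,\D^\alpha w\cdot\D^\alpha F,\\
\mathbf{I_4}&=\frac12\int u\cdot\nabla(gm^2)\,|\D^\alpha w|^2-\int gm^2\,\D^\alpha w\cdot\big([\D^\alpha,u\cdot\nabla]w+\D^\alpha\nabla\Pi(u,w)\big).
\end{align*}
In $\mathbf{I_2}$ we have integrated by parts, using $\dv w=0$ and $m\D^\alpha q\in H^1$.

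Since $U$ is a Schwartz field and $|m'|\lesssim m$, there is $C_1>0$, independent of $K$, such that
\[
\mathbf{I_1}\leqslant C_1\sum_{j\leqslant k}\int\jb{s}^{-\omega}gm^2|\nabla^jw|^2.
\]
We fix $K=8C_1$. Then the term $j=k$ is absorbed by the left side of \eqref{identity}. From now on $1\leqslant g\lesssim1$ and $|\nabla g|\lesssim\rho^2$. The time integral of the remaining terms of $\mathbf{I_1}$ is $\lesssim\sum_{j<k}D_j$.

For $\mathbf{I_2}$, the inequalities \eqref{w3} give
\[
|\nabla(gm^2)|\lesssim\rho m\,(\rho m+\rho^{-1}|m'|)\lesssim\rho m\,|t|^\omega\jb{x}^\omega.
\]
Hence $|\mathbf{I_2}|\lesssim|t|^\omega\|q\|_{k,\jb{x}^\omega}\|\rho m\nabla^kw\|$. If $k\geqslant1$, we use the gain of one derivative in \eqref{q}. If $k=0$, we use \eqref{q} and Proposition \ref{lowest}. We obtain
\[
\int_I|\mathbf{I_2}|\,dt\lesssim
\begin{cases}
D_k^{1/2}\big(\sum_{j<k}D_j\big)^{1/2},&k\geqslant1,\\
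\cA\cB,&k=0.
\end{cases}
\]

By Lemma \ref{sources}, $\int_I|\mathbf{I_3}|\,dt\lesssim\cA\cB$. Finally, we use $|\nabla(gm^2)|\lesssim m^2$ and Lemma \ref{quadratic} with $M_1=\rho^{-2}$ and $M_2=\rho m$ to get
\[
|\mathbf{I_4}|\lesssim\|u\|_{N,\rho^{-2}}\|w\|^2_{N,\rho m},\qquad\int_I|\mathbf{I_4}|\,dt\lesssim\cA^3\leqslant\cA\cB.
\]

We integrate \eqref{identity} in time and note that $\cE(a)^2\leqslant\cA\cB$. After absorbing $D_k^{1/2}$ by Young's inequality, we have
\[
E_k+D_k\lesssim\cA\cB+\sum_{j<k}D_j.
\]
By induction, $E_k+D_k\lesssim\cA\cB$ for all $k\leqslant N$. By symmetry the same bounds hold for $w_+$. Therefore $\cA^2\lesssim\cA\cB$, which is \eqref{goal}.

\subsection{The continuity argument}

We take $C_0\geqslant1$ so that \eqref{goal} holds both for $U_\pm$ and for the time-reversed profiles. We choose $a_0\geqslant(4C_0)^3$ and $\varepsilon_0=(32C_0^2)^{-1}$. By Lemma \ref{finite time}, $\cA$ is a continuous function of $t_*$, and it equals $\cE(a)\leqslant\varepsilon_0$ at $t_*=a$. As long as $\cA\leqslant(4C_0)^{-1}$, the inequality \eqref{goal} gives
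\[
\cA\leqslant2C_0\delta\leqslant2C_0(\varepsilon_0+a_0^{-1})\leqslant(8C_0)^{-1}.
\]
So this bound persists, and the solution extends, as long as $[a,t_*]\subset\{|t|\geqslant a_0\}$. This proves \eqref{main} for $t\geqslant a$, and time reversal gives it for $t\leqslant a$. The Main Energy Estimates are proved.

\section{The proof of the main theorems}\label{proofs}

\subsection{The scattering theorem}

By \eqref{main}, the norms $\|z_\pm\|_{N,m_\pm}$ are bounded on $[a_0,\infty)$, uniformly in $a$. Since $m_+m_-\gtrsim t^\omega$, Lemma \ref{quadratic} gives
\begin{equation}\label{rate}
\Big\|\frac d{dt}\big(w_\pm(t,\cdot\mp te_3)\big)\Big\|_{H^{N-1}}=\|\PP(z_\mp\cdot\nabla z_\pm)\|_{H^{N-1}}\lesssim t^{-\omega}.
\end{equation}
Hence the limits $W_\pm$ exist and satisfy \eqref{scat}. They belong to $\cX$, because $w_\pm(t,\cdot\mp te_3)$ is bounded in $\cX$.

Conversely, let $W_\pm$ be given. For each $a\geqslant a_0$ we pose the data $w_\pm(a,x)=W_\pm(x\pm ae_3)$, for which $\cE(a)\leqslant\varepsilon_0$. The corresponding solutions are bounded in $H^N$ and Lipschitz in $H^{N-1}$ on $[a_0,\infty)$, uniformly in $a$. By \eqref{rate}, they satisfy \eqref{scat} for $a_0\leqslant t\leqslant a$. Along a sequence $a\to\infty$ they converge in $H^{N-1}_{\rm loc}$, locally uniformly in time. The products $z_\mp\cdot\nabla z_\pm$ then converge weakly in $L^2$. So the limit solves \eqref{MHD} and satisfies \eqref{scat} for all $t\geqslant a_0$.

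\subsection{The stability theorem}

Let $U$ be transparent. The zero profile is also transparent, since $2\D_3$ has no eigenvalue. We apply Lemma \ref{finite time}(i) on $[-a_0,a_0]$, and then the Main Energy Estimates with $a=\pm a_0$ and $\sigma=0$. This proves \eqref{stable}.

For the converse we work in the frame of the wave, and we treat the two obstructions separately.

\medskip
\noindent{\bf Step 1:} We show that if the wave is stable, then $L=L_U$ has no eigenvalue.

Let $f\in C_c^\infty$ be real and divergence free, and take the data $w_+(0)=0$, $w_-(0)=\epsilon f$. For fixed $T$, Lemma \ref{finite time}(ii) shows that $\epsilon^{-1}w_-(T)\to e^{-TL}f$ in $L^2$ as $\epsilon\to0$. By \eqref{stable} and Fatou's lemma,
\[
\|\jb{x_3-2T}^\omega e^{-TL}f\|\leqslant C\|f\|_\cX\qquad\text{for all }T>0.
\]
Hence $e^{-TL}f\rightharpoonup0$ as $T\to\infty$. If $\psi$ is an eigenfunction of $L$, the modulus of its inner product with $e^{-TL}f$ does not depend on $T$, so it is zero. Thus $\psi$ is orthogonal to all such $f$, which is impossible.

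\medskip
\noindent{\bf Step 2:} We show that a bounded complete integral curve causes norm inflation.

In this step the constants implicit in $\lesssim$ and $\gtrsim$ do not depend on $T$. Put $\phi(t,x)=X^3_{-t}(x)$ and $\xi=\nabla\phi$. Then $\xi$ never vanishes, and $\mathcal D\phi=0$, where $\mathcal D=\D_t+B\cdot\nabla$. Let $P$ be a point of the bounded curve, and let $P'=-Re_3$ with $R$ as in the proof of Lemma \ref{escape}. Then $\phi(T,P)$ is bounded, while $\phi(T,P')\leqslant-T$. For large $T$, the segment from $P$ to $P'$ therefore contains a point $P_T$ with $|\xi(T,P_T)|\gtrsim T$. We note that $|X_{-T}(P_T)|\lesssim T$.

Choose a real $\chi\in C_c^\infty$ with $\|\chi\|=1$, supported within distance $1$ of $X_{-T}(P_T)$. We take the support so small that $|\xi(T)|\gtrsim T$ on its image under $X_T$. Define a vector amplitude $A$ by the linear transport equation
\[
\mathcal DA=\gamma\xi,\qquad\gamma=-|\xi|^{-2}A\cdot\mathcal D\xi,\qquad A(0)=\chi e_1.
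\]
Then $\mathcal D(A\cdot\xi)=0$, so $A\cdot\xi=0$. It follows that $\mathcal D|A|^2=0$ and $\|A(T)\|=1$. For large $\mu$, let
\[
f_\mu=\mu^{-1}\curl\Big(\frac{A\times\xi}{|\xi|^2}\sin\mu\phi\Big)=A\cos\mu\phi+\mu^{-1}\sin\mu\phi\;\curl\frac{A\times\xi}{|\xi|^2}.
\]
Below, $T$ is fixed, $\mu\to\infty$, and error terms are measured in $L^2$. We have $\mathcal Df_\mu=\nabla(\mu^{-1}\gamma\sin\mu\phi)+O(\mu^{-1})$. Hence $(\D_t+L)f_\mu=O(\mu^{-1})$ on $[0,T]$.

We take the data $w_+(0)=0$ and $w_-(0)=T^{-2}\mu^{-N}f_\mu(0)$. Since $\phi(0,x)=x_3$ and $N\geqslant4$,
\[
\limsup_{\mu\to\infty}\cE(0)\lesssim T^{\omega-2},\qquad\|w_-(0)\|=O(\mu^{-N}),\qquad\|w_-(0)\|_{H^3}=O(\mu^{-1}).
\]
By Lemma \ref{finite time}(ii), the solution exists on $[0,T]$ for large $\mu$, and
\[
y_\mu:=T^2\mu^Nw_-(T)=A(T)\cos\mu\phi(T)+O(\mu^{-1}).
\]
Since $\xi\neq0$, we have $\|y_\mu\|^2\to\frac12$. An integration by parts at time $T$ gives
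\[
\mu^{-1}\int|\xi|^{-2}(\xi\cdot\nabla y_\mu)\cdot A\sin\mu\phi\;\longrightarrow\;-\frac12.
\]
Therefore $\|\nabla y_\mu\|\gtrsim\mu T$ for large $\mu$. By interpolation, $\|y_\mu\|_{H^N}\gtrsim\|\nabla y_\mu\|^N\|y_\mu\|^{1-N}\gtrsim(\mu T)^N$. This means that
\[
\|z_-(T)\|_{H^N}\gtrsim T^{N-2}.
\]
Taking first $T$ and then $\mu$ large, we obtain the norm inflation. It contradicts \eqref{stable}, and the Stability Theorem is proved.

\subsection{The genericity theorem}

We need two lemmas on eigenfunctions.

\begin{Lemma}\label{limit}
Let $U$ be non-trapping, and let $U_n$ be profiles that converge uniformly to $U$. Suppose that $L_{U_n}w_n=i\lambda_nw_n$ and $\|w_n\|=1$. Then, along a subsequence, $\lambda_n\to\lambda$ and $w_n\rightharpoonup w$, where $w\neq0$ and $L_Uw=i\lambda w$.
\end{Lemma}
\begin{proof}
We may assume that $w_n\rightharpoonup w$. By \eqref{Pi L2} and Lemma \ref{linear pressure}, $\Pi(U_n,w_n)\to\Pi(U,w)$ in $L^2$. The escape function of $U$ satisfies $(2e_3+U_n)\cdot\nabla s\geqslant\frac14$ for large $n$. So \eqref{vir eigen} gives $\|\Pi(U_n,w_n)\|\gtrsim1$, and $w\neq0$. We test the equation
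\[
\big((2e_3+U_n)\cdot\nabla-i\lambda_n\big)w_n+\nabla\Pi(U_n,w_n)=0
\]
against a $C_c^\infty$ field that is not orthogonal to $w$. This shows that $\lambda_n$ converges, and we can pass to the limit in the sense of distributions.
\end{proof}

\begin{Lemma}\label{UC}
If $U$ is non-trapping, then $L_U$ has no compactly supported eigenfunction.
\end{Lemma}
\begin{proof}
Suppose that $w$ is supported in a closed cube $Q$ and $(B\cdot\nabla-i\lambda)w+\nabla q=0$, where $q=\Pi(U,w)\in H^1$. Then $q$ is constant, hence zero, outside $Q$. Moreover $-\Delta q=\dv f$ with $f=w\cdot\nabla U$.

Let $\mathcal O$ be an open ball containing $Q$, and let $s$ be the escape function. Since $\nabla s\neq0$, the following classical Carleman estimate holds \cite[Chapter VIII]{Hormander}, \cite[Section 3]{LRL}. If $\psi=e^{\gamma s}$ with $\gamma$ large and fixed, and $\|h\|_\tau=\|e^{\tau\psi}h\|_{L^2(\mathcal O)}$, then for all large $\tau$
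\begin{equation}\label{Carleman}
\tau^{\frac12}\|\nabla h\|_\tau\lesssim\|\Delta h\|_\tau,\qquad h\in H^2_0(\mathcal O).
\end{equation}
We need the known version with a source in divergence form (compare \cite{FL}), which we derive from \eqref{Carleman}. Let $\nu=2\tau\sup_{\mathcal O}|\nabla\psi|$, and let $q_1\in H^1_0(\mathcal O)$ solve $(\nu^2-\Delta)q_1=\dv f$. Multiplying by $e^{2\tau\psi}\bar q_1$, we get
\[
\|\nabla q_1\|_\tau^2+\nu^2\|q_1\|_\tau^2\leqslant\nu\|q_1\|_\tau\|\nabla q_1\|_\tau+\|f\|_\tau\big(\|\nabla q_1\|_\tau+\nu\|q_1\|_\tau\big).
\]
Thus $\|\nabla q_1\|_\tau+\tau\|q_1\|_\tau\lesssim\|f\|_\tau$. Let $\chi\in C_c^\infty(\mathcal O)$ equal $1$ near $Q$, and put $h=q-\chi q_1$. Then
\[
-\Delta h=\nu^2\chi q_1+2\nabla\chi\cdot\nabla q_1+q_1\Delta\chi.
\]
So $h\in H^2_0(\mathcal O)$ and $\|\Delta h\|_\tau\lesssim\tau\|f\|_\tau$. By \eqref{Carleman}, we conclude that $\|\nabla q\|_\tau\lesssim\tau^{1/2}\|w\|_\tau$.

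On the other hand, we multiply the equation for $w$ by $e^{2\tau\psi}\bar w$ and take the real part. Since $B\cdot\nabla\psi\gtrsim1$ on $\mathcal O$, this gives $\tau\|w\|_\tau\lesssim\|\nabla q\|_\tau$. For large $\tau$, the two bounds force $w=0$.
\end{proof}

\noindent{\bf Proof of (i).} Openness follows from Lemmas \ref{escape} and \ref{limit}. If $\|U\|_{L^\infty}<\frac23$, then $B^3\geqslant c=2-\|U\|_{L^\infty}>0$, so $U$ is non-trapping. If $L_U$ had an eigenfunction, then \eqref{vir eigen} with $s=x_3$ and \eqref{Pi L2} would give $2-\|U\|_{L^\infty}\leqslant2\|U\|_{L^\infty}$, which is false.

\medskip
\noindent{\bf Proof of (ii).} The idea is that an eigenfunction has a nonzero harmonic tail. Small eddies placed in this tail make it shed vorticity downstream, which is incompatible with finite energy.

\medskip
\noindent{\bf Step 1:} We reduce to compact supports.

For $x\neq0$, let $\Psi(x)=\int_1^\infty r\,x\times U(rx)\,dr$. Since $r\curl\big(U(rx)\times x\big)=\D_r\big(r^2U(rx)\big)$, we have $\curl\Psi=U$. All derivatives of $\Psi$ decay rapidly at infinity. With $\theta\in C_c^\infty$ equal to $1$ near the origin, consider the continuous linear maps
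\[
U\longmapsto U-\curl\big((1-\theta(x/n))\Psi\big).
\]
For each $n$ their values are supported in a fixed ball. As $n\to\infty$ they converge to the identity, uniformly on $\mathcal K$. By Lemma \ref{escape}, the image of $\mathcal K$ consists of non-trapping profiles for large $n$. So we may assume that all members of $\mathcal K$ are supported in a cube $Q=[-R,R]^3$.

\medskip
\noindent{\bf Step 2:} We construct the perturbation.

Let $(y_j,n_j)_{j\geqslant1}$ be a dense sequence in $[0,1]^2\times\mathbb S^2$. Let $\psi_j\geqslant0$ be a smooth function with integral $1$, supported in the ball of radius $2^{-j-2}$ about the point $(R+1+2^{-j},y_j)$. The projections of these balls to the $x_1$-axis are disjoint. We put
\[
Y=\sum_{j\geqslant1}c_j\curl(\psi_jn_j),
\]
where $c_j>0$ decrease so fast that $Y\in C_c^\infty$. We claim that $U+\kappa Y$ is transparent for all $U\in\mathcal K$ and all sufficiently small $\kappa\neq0$. This implies (ii).

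These profiles are non-trapping by Lemma \ref{escape}. If the claim fails, there are $U_n\to U$ in $\mathcal K$ and nonzero $\kappa_n\to0$ such that $L_{U_n+\kappa_nY}w_n=i\lambda_nw_n$ and $\|w_n\|=1$. Let $(\lambda,w)$ be the limit given by Lemma \ref{limit}. In the half space $\{x_1>R\}$,
\[
(2\D_3-i\lambda_n)w_n+\kappa_nY\cdot\nabla w_n+\nabla q_n=0.
\]
Let $\Gamma(x_h)$ be a smooth $\mathbb C^3$-valued function with compact support in $\{x_1>R\}$, and let $\eta\in C_c^\infty(\R)$ equal $1$ near $0$. We multiply the equation by $\curl\big(\eta(x_3/l)e^{-i\lambda_nx_3/2}\Gamma\big)$ and integrate. The pressure drops out. After an integration by parts, the first term is $O(l^{-1/2})$, because $w_n\in L^2$. We let $l\to\infty$, divide by $\kappa_n$, and then let $n\to\infty$. The result is
\begin{equation}\label{no radiation}
\int(Y\cdot\nabla w)\cdot\curl\big(e^{-i\lambda x_3/2}\,\Gamma\big)=0.
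\end{equation}

\medskip
\noindent{\bf Step 3:} We show that $w$ vanishes outside $Q$, which contradicts Lemma \ref{UC}.

Outside $Q$ we have $(2\D_3-i\lambda)\curl w=0$. Every small ball outside $Q$ can be translated vertically to infinity without meeting $Q$. Along this translation, the pairing of $\curl w$ with a test field supported in the ball has constant modulus, and it tends to zero because $w\in L^2$. So $\curl w=0$ outside $Q$. There $w$ is harmonic and $\nabla w$ is a symmetric matrix.

Let $\xi\in\R^3\setminus\{0\}$ satisfy $\xi_3=-\lambda/2$, and let $\mathbf v\in\R^3$ be orthogonal to $\xi$. Write $\mathbf v=\xi\times\mathbf c$. We choose $\Gamma$ equal to $e^{i\xi_h\cdot x_h}\mathbf c$ near the projection of the $j$-th ball, and zero near the projections of the others. After an integration by parts, \eqref{no radiation} becomes
\[
\int\psi_j\,e^{i\xi\cdot x}\,n_j\cdot\big(\xi\times\nabla(w\cdot\mathbf v)\big)=0.
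\]
We let $j\to\infty$ along subsequences and use the density of $(y_j,n_j)$. We find that $\xi\times\nabla(w\cdot\mathbf v)=0$ on the square $\Sigma=\{R+1\}\times[0,1]^2$. In particular, $\mathbf v\cdot\nabla(w\cdot\mathbf v)=0$ on $\Sigma$.

Every $\mathbf v$ with $\mathbf v_h\neq0$ is orthogonal to some $\xi$ as above. Since $\nabla w$ is symmetric, it follows that $\nabla w=0$ on $\Sigma$. So the harmonic field $w$ has the Cauchy data of a constant on $\Sigma$. By analyticity it is constant on the connected set $\R^3\setminus Q$, and the constant is zero since $w\in L^2$. This proves (ii).

\subsection{A torsional wave with a bound state}

It remains to prove (iii). Let $r=|x|$ and $J=e_3\times x$. Fix $\Omega_0\in C_c^\infty((1,2))$ with integral $1$. For $\mu>0$, put
\[
\Omega=\mu\Omega_0,\qquad U=2\Omega(r)J.
\]
This is a compactly supported profile with $U^3=0$. Let $(k,\ell)$ solve
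\begin{equation}\label{ODE}
k'=\Omega\ell,\qquad\ell'+\frac4r\ell=-\Omega k,\qquad(k,\ell)=(1,0)\ \text{ for }r\leqslant1.
\end{equation}
For $r\geqslant2$, the function $k$ is constant and $\ell$ is a multiple of $r^{-4}$. The argument $\vartheta$ of $k-i\ell$ satisfies $\vartheta'=\Omega-2r^{-1}\sin2\vartheta$ and $\vartheta(1)=0$. Hence $|\vartheta(2)-\mu|\leqslant2\log2$. Since $\vartheta(2)$ is continuous in $\mu$, there is an unbounded set of values of $\mu$ for which $k(2)=0$. We fix one of them and define
\[
h(r)=-\int_r^\infty\ell,\qquad P=\curl(hJ)=2he_3+\frac\ell r\,(r^2e_3-x_3x),\qquad w=P+kJ.
\]
The field $w$ is smooth and divergence free. Since $k$ has compact support and $h$ is a multiple of $r^{-3}$ for $r\geqslant2$, both $w$ and $P$ belong to $H^1$. Moreover $w\neq0$, since $w\cdot J=|J|^2$ for $r\leqslant1$.

By \eqref{ODE}, $\curl P=-\Delta(hJ)=\Omega kJ$. Therefore
\[
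\D_3P=\nabla P^3-\Omega k\,e_3\times J,\qquad e_3\times P=-\frac{\ell x_3}rJ,\qquad\D_3(kJ)=\frac{k'x_3}rJ.
\]
Since $w$ is axisymmetric, $J\cdot\nabla w=e_3\times w$. Combining these identities, we obtain
\[
\tfrac12B\cdot\nabla w=\D_3w+\Omega\,e_3\times w=\nabla P^3+(k'-\Omega\ell)\frac{x_3}rJ=\nabla P^3.
\]
Hence $L_Uw=0$, and $U$ is not transparent. This completes the proof of the Genericity Theorem.

\begin{thebibliography}{99}
\bibitem{Abe} K. Abe, \emph{Stability of Chandrasekhar's nonlinear force-free fields}, arXiv:2206.00899.
\bibitem{AHS} S. Agmon, I. Herbst and E. Skibsted, \emph{Perturbation of embedded eigenvalues in the generalized $N$-body problem}, Comm. Math. Phys. 122 (1989), 411--438.
\bibitem{Alfven} H. Alfv\'en, \emph{Existence of electromagnetic-hydrodynamic waves}, Nature 150 (1942), 405--406.
\bibitem{Alinhac} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.
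\bibitem{AZ} J. Anderson and S. Zbarsky, \emph{Stability and instability of traveling wave solutions to nonlinear wave equations}, arXiv:2008.05006.
\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, \emph{Longtime dynamics of a conductive fluid in the presence of a strong magnetic field}, Trans. Amer. Math. Soc. 305 (1988), 175--191.
\bibitem{CKS} R. Caflisch, I. Klapper and G. Steele, \emph{Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD}, Comm. Math. Phys. 184 (1997), 443--455.
\bibitem{Cai} Y. Cai, \emph{Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD}, arXiv:2609.10009.
\bibitem{CaiLei} Y. Cai and Z. Lei, \emph{Global well-posedness of the incompressible magnetohydrodynamics}, Arch. Ration. Mech. Anal. 228 (2018), 969--993.
\bibitem{CaiLei2} Y. Cai and Z. Lei, \emph{Global current-vortex sheets in the two-dimensional ideal incompressible MHD}, arXiv:2410.20782.
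\bibitem{ChaShao} L. D. Cha and A. Shao, \emph{Global stability of traveling waves for $(1+1)$-dimensional systems of quasilinear wave equations}, arXiv:2008.09991.
\bibitem{Chandra} S. Chandrasekhar, \emph{On the stability of the simplest solution of the equations of hydromagnetics}, Proc. Nat. Acad. Sci. U.S.A. 42 (1956), 273--276.
\bibitem{DuanLi} J. Duan and M. Li, \emph{Quantitative finite-time approximation of scattering fields for Alfv\'en waves in ideal MHD}, arXiv:2610.11595.
\bibitem{FL} C. Fabre and G. Lebeau, \emph{Prolongement unique des solutions de l'\'equation de Stokes}, Comm. Partial Differential Equations 21 (1996), 573--596.
\bibitem{FV} S. Friedlander and M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. 66 (1991), 2204--2206.
\bibitem{HHW} C. He, X. Huang and Y. Wang, \emph{On some new global existence results for 3D magnetohydrodynamic equations}, Nonlinearity 27 (2014), 343--352.
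\bibitem{HXY} L.-B. He, L. Xu and P. Yu, \emph{On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves}, Ann. PDE 4 (2018), Paper No. 5.
\bibitem{Hormander} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem{Kasper} J. C. Kasper et al., \emph{Alfv\'enic velocity spikes and rotational flows in the near-Sun solar wind}, Nature 576 (2019), 228--231.
\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966), 258--279.
\bibitem{Koch} H. Koch, \emph{Transport and instability for perfect fluids}, Math. Ann. 323 (2002), 491--523.
\bibitem{LRL} J. Le Rousseau and G. Lebeau, \emph{On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations}, ESAIM Control Optim. Calc. Var. 18 (2012), 712--747.
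\bibitem{Li} M. Li, \emph{Inverse scattering of Alfv\'en waves in three dimensional ideal magnetohydrodynamics}, Adv. Math. 435 (2023), 109363.
\bibitem{LiYu} M. Li and P. Yu, \emph{On the rigidity from infinity for nonlinear Alfv\'en waves}, arXiv:2001.01834.
\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A 3 (1991), 2644--2651.
\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020), 821--883.
\bibitem{Mourre} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981), 391--408.
\bibitem{Schmidt} P. G. Schmidt, \emph{On a magnetohydrodynamic problem of Euler type}, J. Differential Equations 74 (1988), 318--335.
\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
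\bibitem{Walen} C. Wal\'en, \emph{On the theory of sunspots}, Ark. Mat. Astron. Fys. 30A (1944), no. 15.
\bibitem{WZ} D. Wei and Z. Zhang, \emph{Global well-posedness of the MHD equations in a homogeneous magnetic field}, Anal. PDE 10 (2017), 1361--1406.
\end{thebibliography}

\end{document}
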